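\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\M{\mathcal{M}}
\def\e{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dv{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[The wind-tree model beyond Baire category]
{Ergodicity of the Ehrenfest wind-tree model beyond Baire category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Baire generic wind-tree configuration is known to have infinite ergodic
index in almost every direction. We replace genericity by an explicit
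condition, and then turn to random configurations. For every stationary
ergodic law the flow seen from the particle is ergodic in almost every
direction, and it is weakly mixing unless the trees are aligned on a grid.
For a Gibbs gas of well separated trees with smooth repulsion it is weakly
mixing in \emph{every} direction not parallel to the sides. As a consequence
the four directions of motion equalize at fixed density, as the Ehrenfests
predicted.
\end{abstract}
\maketitle

\section{Introduction}

The wind-tree model appears in the 1912 encyclopedia article of Paul and
Tatiana Ehrenfest \cite{EhEh}, as an illustration of Boltzmann's
$H$-theorem. Point particles travel in the plane and bounce off fixed,
parallel, congruent squares, the trees. The Ehrenfests wanted the trees to be
scattered irregularly, with uniform density, and far apart from one another.
Each particle has only four directions available. The question is whether
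many particles, all launched the same way, end up equally shared among the
four.

M\'alaga Sabogal and Troubetzkoy \cite{MSTr3} proved that, for a Baire
generic configuration and almost every direction, all Cartesian powers of the
billiard flow are ergodic. They also obtained generic minimality, ergodicity
and unique ergodicity \cite{MSTr1,MSTr2,MSTr4}. Their argument does not decide
whether a given configuration has this property. Moreover a generic
configuration contains nearly closed rings of trees and arbitrarily large
clearings, so it is neither dilute nor homogeneous. Finally, since the
invariant measure is infinite, only weighted or induced forms of equalization
follow.

We prove three results. Theorem \ref{t:explicit} gives the conclusion of
\cite{MSTr3} under an explicit hypothesis, which generic configurations
satisfy. Theorem \ref{t:ae} is its counterpart for an arbitrary stationary
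random configuration. Theorem \ref{t:every} removes the exceptional set of
directions for a class of laws which meet all the requirements of the
Ehrenfests. This matters for their question, because they work with one
specific direction, that of the diagonals of the trees.

Much is known about periodic configurations. In almost every direction the
flow is recurrent \cite{AvHu}, diffuses anomalously \cite{DeHuLe} and is not
ergodic \cite{FrUl}. For such configurations Theorem \ref{t:ae} reduces to
cases of the theorems of Kerckhoff, Masur and Smillie \cite{KeMaSm} and of
Arana-Herrera, Chaika and Forni \cite{ArChFo}, neither of which is used here.
The ergodic and kinetic results on random configurations that we know of
concern the limit of small trees \cite{Ga,LuTo}; see \cite{DeHuVa} for the
situation at fixed density. Theorem \ref{t:explicit} is similar in spirit to
the explicit criterion of Vorobets for polygons \cite{Vo}.

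Our method is analytic. The isometry between the two Cauchy--Riemann operators
of a translation surface, used in Lemma \ref{l:super}, is due to Forni
\cite{Fo}. The closest work is the recent proof by OpenAI that irrational
triangular billiards are ergodic and weakly mixing \cite{OA1,OA2}. Building on
Forni and Moll \cite{FoMo}, it shows by smoothing away from the cone points
that bounded invariant functions are also invariant in the transverse
direction. Proposition \ref{p:ae} is a statement of the same kind. We derive
it from a superharmonic function on the Teichm\"uller disc, which resembles
the reciprocal of an extremal length (compare \cite{Mi}), and from an estimate
related to the ergodicity criteria of Masur and Trevi\~no \cite{Ma,Tre}. This
form of the argument can be used in infinite area. It also lets the randomness
of the trees take the place of the average over directions, which is the main
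new step.

\section{Definitions and main results}

We rotate and rescale the picture of \cite{MSTr3}, so that a \emph{tree} is a
closed unit square with horizontal and vertical sides. A \emph{configuration}
is a nonempty set $g$ of centers $z_j=(x_j,y_j)$ whose trees are pairwise
disjoint. The \emph{table} $\B^g$ is the complement of the interiors of the
trees. We write $\Lambda_L=[-L,L]^2$.

A particle launched in the direction $\theta$ has velocity
$(\e_1\cos\theta,\e_2\sin\theta)$ with $\e\in\{\pm1\}^2$. Its phase space is
$S^g=\B^g\times\{\pm1\}^2$, with the four sheets glued along the sides of the
trees according to the law of reflection. In the charts $(\e_1x,\e_2y)$ this
is a connected translation surface, with cone points of angle $6\pi$ at the
corners. The \emph{billiard flow} $\phi^\theta_t$ is its straight line flow in
the direction $\theta$. It preserves the product of area with the uniform
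probability on the signs. It has \emph{infinite ergodic index} if all its
Cartesian powers are ergodic.

Let $\Gamma_x$ be the group generated by $1$ and the differences $x_j-x_k$,
and define $\Gamma_y$ likewise. We call $g$ \emph{irregular} if both groups
are dense in $\R$.

An \emph{enclosure} of size $W$ and gap $\delta$ is a bounded polygon
$E\subset\B^g$, holes allowed, with horizontal and vertical sides, such that
\begin{itemize}
\item its area and its number of vertices are at most $W$, where every corner
of a tree lying on $E$ counts as a vertex;
\item each of its sides either lies on a tree or has length at most $\delta$.
\end{itemize}

\begin{theorem}\label{t:explicit}
Let $g$ be irregular. Suppose that there are enclosures $E_n$, of size $W_n$
and gap $\delta_n$, such that each bounded part of $\B^g$ lies in all but
finitely many $E_n$, and
\begin{equation}\label{e:gap}
W_n^K=o\big(\log\log(1/\delta_n)\big)\quad\text{for every }K\ge1.
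\end{equation}
Then
\begin{enumerate}
\item $\phi^\theta_t$ has infinite ergodic index for almost every $\theta$;
\item for all directions $\theta_1,\dots,\theta_K$ and speeds
$c_1,\dots,c_K>0$, the flow
$\phi^{\theta_1+\beta}_{c_1t}\times\dots\times\phi^{\theta_K+\beta}_{c_Kt}$
is ergodic for almost every $\beta$.
\end{enumerate}
\end{theorem}

\begin{remark}
To get examples, place square rings of trees with gaps
$\exp(-\exp\exp W_n)$ at any sparse sequence of radii, and fill the rest of
the plane arbitrarily. The hypothesis is also generic in the Hausdorff
topology of \cite{MSTr3}. Indeed, disjointness and irregularity are generic,
such a ring can be added far from the origin, and its enclosure survives small
perturbations. Thus Theorem \ref{t:explicit} and Fubini's theorem give both
ergodicity statements of \cite{MSTr3}, although our set of directions depends
on $g$. By \cite{FrUl}, irregularity alone is not sufficient.
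\end{remark}

Now let $\PP$ be a probability measure on configurations which is invariant
and ergodic under the translations of the plane. We call it a \emph{stationary
law}. Let $M=\{(g,\e):0\in\B^g\}$, with the probability $\mu$ proportional to
$\PP$ times counting measure. If the particle starting at $(0,\e)$ is at
$(z_t,\e_t)$ at time $t$, put $\Phi^\theta_t(g,\e)=(g-z_t,\e_t)$. This is the
\emph{flow seen from the particle}. It preserves $\mu$. Irregularity has
probability zero or one.

\begin{theorem}\label{t:ae}
For every stationary law, $\Phi^\theta_t$ is ergodic for almost every
$\theta$. If $g$ is almost surely irregular, it is weakly mixing for almost
every $\theta$. Otherwise it is weakly mixing for no $\theta$.
\end{theorem}

Periodic configurations show that exceptional directions can occur. To exclude
them we assume that the law hardly notices a slight stretching of the plane.
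We call a stationary law a \emph{dilute gas} if there are $r_0>2$ and $C$ such
that:
\begin{itemize}
\item[(G1)] almost surely $\|z_j-z_k\|_\infty\ge r_0$ for all $j\ne k$;
\item[(G2)] if $L\ge1$, $\frac12\le\lambda\le2$, and $D$ is one of the maps
$(x,y)\mapsto(\lambda x,y)$, $(x,y)\mapsto(x,\lambda y)$, then the laws of
$g\cap\Lambda_L$ and $Dg\cap\Lambda_L$ are within $C|\lambda-1|L$ in total
variation.
\end{itemize}

\begin{theorem}\label{t:every}
For a dilute gas, $\Phi^\theta_t$ is weakly mixing for every
$\theta\in(0,\pi/2)$.
\end{theorem}

The range is optimal, since for $\theta=0$ and $\theta=\pi/2$ one of the signs
is conserved. Products of weakly mixing flows are ergodic. Hence
$\Phi^{\theta_1}_{c_1t}\times\dots\times\Phi^{\theta_K}_{c_Kt}$ is ergodic for
all $\theta_k\in(0,\pi/2)$ and $c_k>0$.

\begin{proposition}\label{p:gibbs}
Let $\omega:\R^2\to[0,1]$ be even and $C^2$, equal to $0$ on $\Lambda_{r_0}$
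for some $r_0>2$, and equal to $1$ outside a bounded set. At every activity
$\alpha>0$, every stationary ergodic Gibbs measure with pair potential
$-\log\omega$ is a dilute gas.
\end{proposition}

Such measures exist \cite{Ru}. The proof of the proposition is given in the
appendix.

\subsection{The Ehrenfests' question}
Launch $K$ particles in the direction $\theta$ in one and the same
configuration. Let $f_i(t)$, $1\le i\le4$, be the number of them moving in the
$i$th direction at time $t$.

\begin{corollary}\label{c:ehr}
Let $\PP$ be a stationary law.
\begin{enumerate}
\item If $\Phi^\theta_t$ is ergodic, then for almost every $g$ and almost all
initial positions,
$$\frac1T\int_0^Tf_i(t)\,dt\longrightarrow\frac K4 .$$
\item Suppose that $\Phi^\theta_t$ is weakly mixing, and choose the positions
independently and uniformly in $\B^g\cap\Lambda_L$. For each $t$ and almost
every $g$, the law of $(f_1(t),\dots,f_4(t))$ converges as $L\to\infty$ to a
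law independent of $g$. As $t\to\infty$ in a set of density one, this law
tends to the multinomial law with $K$ trials and four equal probabilities.
\end{enumerate}
For a dilute gas both conclusions hold for every $\theta\in(0,\pi/2)$, in
particular for the Ehrenfests' direction $\pi/4$.
\end{corollary}

\begin{proof}
Part (1) is Birkhoff's theorem for the indicator of $\{\e=i\}$, applied to
each particle. For (2), consider the probability, given $g$, that one particle
has direction $i$ at time $t$. By the ergodic theorem for translations it
converges to $4\mu(\e=(1,1),\ \e_t=i)$. By weak mixing this tends to $1/4$
along a set of density one. Given $g$, the particles are independent.
\end{proof}

Unlike in \cite{MSTr3}, these are the actual particle counts in actual time,
with no weights and no inducing.

\section{Proofs of the wind-tree results}

\subsection{An energy functional}\label{s:energy}
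Let $(\M,\mu)$ be either a product of $K$ translation surfaces or the power
$M^K$. Fix similarities $A_1,\dots,A_K$ of the plane; they are the identity
except in the proof of Theorem \ref{t:explicit}. For $w\in\R^2$ let $T_w$ move
the $k$th particle along a straight segment of its surface with holonomy
$A_kw$. This map is defined almost everywhere and preserves $\mu$. We write
$T_wu=u\circ T_w$, and call $T_{t(1,m)}$ the flow of \emph{slope} $m$. Let $X$
and $Y$ be the skew-adjoint generators of the \emph{horizontal} and
\emph{vertical} groups $T_{(t,0)}$ and $T_{(0,t)}$.

For $\tau=m+i\eta$ with $\eta>0$, let $|\cdot|_\tau$ be the Euclidean norm on
$\R^2$ with orthonormal basis
$$e=\eta^{-1/2}(1,m),\qquad e'=\eta^{1/2}(0,1).$$
Let $r_\tau(p)$ be the infimum of $|w|_\tau$ over those $w$ for which some
particle meets a cone point on the way from $p$ to $T_wp$. We call the map
$w\mapsto T_wp$ on the disc $|w|_\tau<r_\tau(p)$ a \emph{plaque}. On a plaque
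$X$ and $Y$ are the partial derivatives, and $r_\tau$ is $1$-Lipschitz for
$|\cdot|_\tau$.

The basis $e,e'$ has determinant one. So the segments of
$|\cdot|_\tau$-length less than $\rho$ issuing from one cone point fill an
area $O(\rho^2)$, uniformly in $\tau$. When $\mu$ is finite this gives
\begin{equation}\label{e:vol}
\mu(r_\tau<\rho)\le C_0\rho^2\qquad\text{for all }\tau\text{ and }\rho.
\end{equation}
On $M^K$ this uses stationarity and the bounded density of the corners. On the
$K$th power of the unfolding of an enclosure of size $W$, with all vertices
counted as cone points, we can take $C_0=O(W^K)$.

Let $\D$ be the space of bounded complex functions which vanish outside a set
of finite measure, vanish on $\{r_i<a\}$ for some $a>0$, and are uniformly
Lipschitz on the plaques. Here $r_i$ is $r_\tau$ for $\tau=i$. We have
\begin{equation}\label{e:comm}
\langle Xu,Yv\rangle=\langle Yu,Xv\rangle\qquad(u,v\in\D).
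\end{equation}
Indeed, mollify $v$ along the plaques at a scale smaller than $a/4$. The
resulting function satisfies $XYv=YXv$, so \eqref{e:comm} holds for it by
skew-adjointness, and we may let the scale tend to zero. In particular
$\langle Xu,Yu\rangle$ is real. Therefore
\begin{equation}\label{e:Q}
Q_\tau(u):=\eta^{-1}\|(X+\tau Y)u\|_2^2
=\eta^{-1}\|(X+mY)u\|_2^2+\eta\|Yu\|_2^2 .
\end{equation}
The right side is $\|\partial_eu\|_2^2+\|\partial_{e'}u\|_2^2$. For
$f\in L^1(\mu)$ and $N>0$ define
$$R(\tau)=\sup\big\{\Re\langle f,u\rangle-NQ_\tau(u):\ u\in\D,\ |u|\le1\big\}.$$
Clearly $0\le R\le\|f\|_1$, and only functions with
$NQ_\tau(u)\le\|f\|_1$ matter in the supremum.

\begin{lemma}\label{l:super}
$R$ is continuous and superharmonic on the upper half plane.
\end{lemma}

\begin{proof}
As $\tau'\to\tau$ the ratio $Q_{\tau'}/Q_\tau$ tends to $1$ uniformly on $\D$,
which gives continuity. Fix $\tau_0$ with imaginary part $\eta_0$, and put
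$$\partial_+=\eta_0^{-1/2}(X+\tau_0Y),\quad
\partial_-=\eta_0^{-1/2}(X+\bar\tau_0Y),\quad
z=\frac{\tau-\tau_0}{\tau-\bar\tau_0}.$$
We use $z$ as the parameter in place of $\tau$. A direct computation gives
$$Q_z(u)=\frac{\|\partial_+u-z\partial_-u\|_2^2}{1-|z|^2}.$$
By \eqref{e:comm}, $\|\partial_+u\|_2=\|\partial_-u\|_2$. Hence there is a
contraction $U$ of $L^2$ with $U\partial_+u=\partial_-u$ for all $u\in\D$.

Fix $s<1$; the integrals below are averages over the circle $|z|=s$. Let
$u_z\in\D$ be piecewise constant in $z$. Put $u=\int u_z$ and $h=\partial_+u$.
Since $\partial_+u_z=(1-zU)^{-1}(\partial_+-z\partial_-)u_z$, we have
$$\|h\|_2^2=\int\big\langle(1-\bar zU^*)^{-1}h,\,
(\partial_+-z\partial_-)u_z\big\rangle .$$
Parseval's identity gives
$$\int\|(1-\bar zU^*)^{-1}h\|_2^2=\sum_{n\ge0}s^{2n}\|U^{*n}h\|_2^2
\le\frac{\|h\|_2^2}{1-s^2}.$$
By Cauchy--Schwarz, $Q_0(u)=\|h\|_2^2\le\int Q_z(u_z)$. Taking each $u_z$
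nearly optimal for $R(z)$, we obtain $R(0)\ge\int R(z)$.
\end{proof}

Next we approximate invariant functions by functions of small energy. Fix a
smooth probability density $\kappa$ supported in $[-1,1]$. For $F\in L^2$ put
$$F_\sigma=\int\kappa(t)\,T_{(0,\sigma t)}F\,dt .$$
If $\nu$ is the spectral measure of $F$ for the vertical group, then
$\|\sigma YF_\sigma\|_2^2=\int|\sigma\xi\,\hat\kappa(\sigma\xi)|^2d\nu(\xi)$.
Consequently
\begin{equation}\label{e:square}
\lim_{\sigma\to0}\|\sigma YF_\sigma\|_2=0,\qquad
\int_0^\infty\|\sigma YF_\sigma\|_2^2\,\frac{d\sigma}\sigma\le C\|F\|_2^2 .
\end{equation}

\begin{lemma}\label{l:approx}
Let $\mu$ be finite, $\tau=m+i\eta$, $0<a<1/4$ and $\sigma=a\sqrt\eta/2$.
Suppose that $|F|\le1$, and that $F$ is constant along the lines of slope $m$
in the discs $|w|_\tau<3a/4$ centered at the points of $\{r_\tau>a\}$. Then
there is $u\in\D$, with $|u|\le1$, which vanishes on $\{r_\tau\le a\}$, equals
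$F_\sigma$ outside a set of measure $C_0a$, and satisfies
$$Q_\tau(u)\le\frac{CC_0}{\log(1/a)}+\frac{8}{a^2}\|\sigma YF_\sigma\|_2^2 .$$
\end{lemma}

\begin{proof}
Let $\chi$ be $0$ where $r_\tau\le a$, $1$ where $r_\tau\ge\sqrt a$, and
affine in $\log r_\tau$ in between. Put $u=\chi F_\sigma$. Since
$|(0,\sigma)|_\tau=a/2$, on $\{r_\tau>a\}$ the function $F_\sigma$ is a
convolution inside one of the given discs. There it satisfies
$\partial_eF_\sigma=0$ and $|YF_\sigma|\le C/\sigma$. So $u\in\D$, and
$$Q_\tau(u)\le2\|\partial_e\chi\|_2^2+2\|\partial_{e'}\chi\|_2^2
+2\eta\|YF_\sigma\|_2^2 .$$
The gradient of $\chi$ is supported in $\{a<r_\tau<\sqrt a\}$, where it is at
most $2/(r_\tau\log(1/a))$. By \eqref{e:vol} each dyadic range of $r_\tau$
contributes $O(C_0/\log^2(1/a))$, and there are $O(\log(1/a))$ such ranges.
Finally $\eta=4\sigma^2/a^2$.
\end{proof}

Let $\eta\to0$ and then $a\to0$. We find that if $\mu$ is finite and $F$ is
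invariant under the flow of slope $m$, with $|F|\le1$, then
\begin{equation}\label{e:liminf}
\liminf_{\eta\to0}R(m+i\eta)\ge|\langle f,F\rangle| .
\end{equation}

\subsection{Almost every direction}

\begin{proposition}\label{p:ae}
Let $\M=M^K$, or let $\M=(S^g)^K$ where $g$ has enclosures as in Theorem
\ref{t:explicit}. For almost every $m$, every bounded function invariant under
the flow of slope $m$ is invariant under the horizontal and vertical flows.
\end{proposition}

\begin{proof}
We first find probability measures $\nu_n$, carried by intervals shrinking to
$0$, such that
\begin{equation}\label{e:window}
\underline R(m):=\liminf_{n\to\infty}\int R(m+i\eta)\,d\nu_n(\eta)
\ge|\langle f,F\rangle|
\end{equation}
for every $m$ and every $F$ invariant for the slope $m$ with $|F|\le1$. On
$M^K$ this follows from \eqref{e:liminf}.

On $(S^g)^K$ put $t_n=\log(1/\delta_n)$ and $a=t_n^{-1/4}$. Let $\nu_n$ be
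proportional to $d\eta/\eta$ on $[\delta_n,\delta_n^{1/2}]$. Regard $E_n$ as a
closed billiard table, and restrict $F$ to the $K$th power of its unfolding.
The restriction is invariant except across the short sides which do not lie on
trees. These have $|\cdot|_\tau$-length $O(\sqrt{\delta_n})$, which is less
than $a/4$ for large $n$. So the discs in Lemma \ref{l:approx} do not meet
them, and the lemma applies. It yields functions $u_\eta$ which vanish near
the short sides, and hence extend by zero to elements of $\D$ on $(S^g)^K$. By
\eqref{e:square} and \eqref{e:gap},
$$\int Q_{m+i\eta}(u_\eta)\,d\nu_n(\eta)
\le\frac{CW_n^K}{\log t_n}+\frac{CW_n^K}{\sqrt{t_n}}\longrightarrow0 .$$
Also $C_0a\to0$ and $\sigma\to0$. Thus $u_\eta\to F$ in measure on bounded
sets, uniformly over the support of $\nu_n$. This proves \eqref{e:window}.

Let $\mathcal I\subset L^\infty$ be the weak-$*$ closed space of functions
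invariant under both the horizontal and the vertical flow. Suppose that
$f\in L^1$ annihilates $\mathcal I$. Then $R(i)\to0$ as $N\to\infty$.
Otherwise there would be functions $|u_N|\le1$ with
$\Re\langle f,u_N\rangle\ge c>0$ and $\|Xu_N\|_2+\|Yu_N\|_2\to0$. Any weak-$*$
limit of them would lie in $\mathcal I$, a contradiction.

By Lemma \ref{l:super},
$$R(i+i\eta)\ge\frac1\pi\int_\R\frac{R(m+i\eta)}{1+m^2}\,dm .$$
Integrate against $\nu_n$ and apply Fatou's lemma to get
$$\frac1\pi\int_\R\frac{\underline R(m)}{1+m^2}\,dm\le R(i).$$
Now let $N\to\infty$. By \eqref{e:window}, for almost every $m$ the function
$f$ annihilates all bounded functions invariant for the slope $m$. Apply this
to a countable dense subset of the annihilator of $\mathcal I$ in $L^1$.
\end{proof}

\begin{lemma}\label{l:joint}
Let $g$ be irregular and let $Z$ be a product of wind-tree surfaces. A bounded
function $F$ on $S^g\times Z$ which is invariant under the horizontal and
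vertical flows does not depend on the first variable.
\end{lemma}

\begin{proof}
Put $G(p)=F(p,\cdot)\in L^\infty(Z)$, and compose the charts of $S^g$ with
$A_1^{-1}$. The flows on $Z$ define weak-$*$ continuous groups $H_t,V_t$ on
$L^\infty(Z)$. Moving $p$ by $(t,0)$ replaces $G(p)$ by $H_tG(p)$, and moving
it by $(0,t)$ replaces $G(p)$ by $V_tG(p)$, almost everywhere. By Fubini's
theorem in coordinate rectangles, $G$ has a weak-$*$ continuous version away
from the cone points, for which
\begin{equation}\label{e:HV}
G(p+w)=H_{w_1}V_{w_2}G(p)=V_{w_2}H_{w_1}G(p)\quad\text{for small }w .
\end{equation}
The same formulas extend $G$ to a cone point from each of the twelve quadrants
around it. Adjacent quadrants share an edge, so they give the same value. Thus
\eqref{e:HV} holds at the cone points too.

It follows that $H_t$ and $V_{t'}$ commute on $G(p)$ for small $t,t'$, locally
uniformly in $p$. Closed balls of $S^g$ are compact. So we may subdivide
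arbitrary $t,t'$ into small steps and exchange these one at a time. Hence the
two groups commute on the range of $G$, and define an action of $\R^2$ on it.
Moving $p$ along a path with holonomy $w$ acts on $G(p)$ by $w$.

Join two vertical sides, with abscissas $x$ and $x'$, by a path on the sheet
$(1,1)$, and return along the same path on the sheet $(-1,1)$. In the original
charts this loop has holonomy $(2(x'-x),0)$. Horizontal sides give the
analogous loops. Thus the stabilizer of $G(p)$ contains
$A_1^{-1}(2\Gamma_x\times2\Gamma_y)$. It is closed, so it is $\R^2$, and $G$
is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:explicit}]
Let $A_k$ be $c_k$ times the rotation by $\theta_k$. Up to a constant change
of time, the flow of slope $\tan\beta$ is the flow in (2). Apply Proposition
\ref{p:ae}, and then Lemma \ref{l:joint} to each variable. Part (1) is the
case $\theta_k=0$, $c_k=1$, taken for all $K$.
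\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ae}]
A function $F$ on $M$ defines the function $F_g(z,\e)=F(g-z,\e)$ on $S^g$. If
$F$ is invariant under the horizontal and vertical flows, then $F_g$ is
constant, because $S^g$ is connected. The constant is a translation invariant
function of $g$, so $F$ is constant. Proposition \ref{p:ae} with $K=1$ now
gives ergodicity. In the irregular case the same argument works on $M^2$, by
Lemma \ref{l:joint}, and gives weak mixing.

Otherwise we have, say, $\Gamma_x=\frac1n\Z$ almost surely. The function
$\exp(-2\pi in\e_1(x_j+\frac12))$ does not depend on $j$, and it equals $1$
when the particle is on a vertical side. It is therefore a nonconstant
eigenfunction, with eigenvalue $2\pi n\cos\theta$.
\end{proof}

\subsection{Every direction}
Let $\PP$ be a dilute gas. The hypotheses are symmetric in the two axes, so we
may assume that $m=\tan\theta\in(0,1]$. The idea is that changing the slope
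amounts to stretching the configuration, which (G2) permits. Stretching would
change the shape of the trees, so we first replace them by vertical slits.

Put $\ell=(1+m)/2$ and $I_j=\{x_j\}\times[y_j-\ell,y_j+\ell]$. Take four
copies of the plane, with charts $(\e_1x,\e_2y)$, and cut them along the slits
$I_j$. A point of $I_j$ on the sheet $\e$ has \emph{height} $s=\e_2(y-y_j)$.
Reglue so that an orbit of slope $m$ arriving on the sheet $\e$ at height $s$
continues
\begin{itemize}
\item[(a)] on the sheet $(-\e_1,\e_2)$ from height $s-m$, if
$\frac{m-1}2<s<\ell$;
\item[(b)] on the sheet $(\e_1,-\e_2)$ from height $s+1$, if
$-\ell<s<\frac{m-1}2$.
\end{itemize}
This defines a translation surface $\Sigma^g$, with a bounded total cone angle
on each slit. The gluing depends on $m$, and it stays fixed when $\tau$ varies
below.

By (G1) the rectangles $Z_j=z_j+[-\frac12,\frac12]\times[-1,1]$ are disjoint.
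Each contains its tree and its slit. In the chart centered at $z_j$, the line
of slope $m$ through $(0,s)$ hits the left side of the tree in case (a) and
the bottom side in case (b). It misses the tree if $|s|>\ell$. In the chart of
the new sheet, the reflected line passes through $(0,s-m)$ in case (a) and
through $(0,s+1)$ in case (b). Hence an orbit entering $Z_j$ leaves it at the
same point and on the same sheet in $S^g$ and in $\Sigma^g$. The vertical
distance travelled meanwhile is larger by $m$ in $\Sigma^g$ in case (a), and
is the same in all other cases.

From now on $\M$ is the set of all pairs $(g,\e)$, and $\mu$ is $\PP$ times
the uniform probability on the signs. The map $T_w$ moves the particle on
$\Sigma^g$ and recenters the configuration. For $k\in\R$ define the
\emph{$k$-twisted} action on functions by
$$T_wu=e^{-ikw_2+ikmn}\,u\circ T_w ,$$
where $n$ is the algebraic number of crossings of type (a) along the segment.
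This is parallel transport for a flat unitary connection, and it can be
trivialized on each plaque. Section \ref{s:energy} therefore applies without
change, with derivatives and Lipschitz conditions taken in these
trivializations. We write $Y_t$ for the twisted operator $T_{(0,t)}$. Vertical
lines almost surely miss the slits, so
$$Y_tu(g,\e)=e^{-ikt}u\big(g-(0,\e_2t),\e\big).$$

Let $h$ be an eigenfunction of $\Phi^\theta_t$ with $|h|=1$ and eigenvalue
$k\sin\theta$. Keep its values outside the rectangles $Z_j$, and extend them
along the orbits of $\Sigma^g$. By the comparison of vertical distances above,
we obtain a function on $\M$ of modulus one which is invariant under the
$k$-twisted flow of slope $m$.

\begin{lemma}\label{l:key}
There is a constant $C$, depending only on $\PP$ and $m$, with the following
property. If $k\in\R$, and $h$ has modulus one and is invariant under the
$k$-twisted flow of slope $m$, then
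$$\mu\big(|Y_th-h|>\tfrac12\big)\le Ct^2\qquad\text{for all }t\in\R .$$
\end{lemma}

\begin{proof}
Throughout, $C$ depends only on $\PP$ and $m$. Let $b$ be the measure in
question, and assume $b>0$.

\smallskip\noindent\emph{Step 1: two bounds.}
Consider the function equal to $(h-Y_th)/|h-Y_th|$ on the set in the
statement, and to $0$ elsewhere. Approximate it in $L^1$ by a Lipschitz
function $v$ of $\e$ and of finitely many sums $\sum_j\varphi(z_j)$ with
$\varphi\in C_c^\infty(\R^2)$. We can arrange that
$$|v|\le1,\qquad\|v\|_1\le2b,\qquad\Re\langle v,h-Y_th\rangle\ge b/3 .$$
Define $R$ using $f=v-Y_{-t}v$, so that $\|f\|_1\le4b$. Put
$\rho(\eta)=R(m+i\eta)$. By \eqref{e:liminf},
\begin{equation}\label{e:low}
\liminf_{\eta\to0}\rho(\eta)\ge b/3 .
\end{equation}
On the other hand
$|\langle f,u\rangle|=|\langle v,u-Y_tu\rangle|\le\sqrt{2b}\,|t|\,\|Yu\|_2$.
So \eqref{e:Q} gives
\begin{equation}\label{e:up}
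\rho(\eta)\le\frac{bt^2}{2N\eta}.
\end{equation}

\smallskip\noindent\emph{Step 2: changing the slope.}
We claim that if $N$ is large enough, depending on $f$ and $b$, then
\begin{equation}\label{e:slope}
R(m'+i\eta)\ge\rho(\eta)-Cb\,(N\eta/b)^{1/8}
\quad\text{whenever }|m'-m|\le2\eta .
\end{equation}
Put $q=N\eta/b$. Since $0\le R\le4b$, we may assume $q<1$. Set
$$\delta=q^{1/8},\qquad L=q^{1/4}/\eta,\qquad\lambda=m'/m,\qquad
D(x,y)=(\lambda x,y).$$
Then $\delta L\ge N/b$ is large, $\eta=bq/N$ is small, and
$|\lambda-1|\le C\eta$. By (G2) there is a coupling of two configurations
$g,g'$, both of law $\PP$, such that the event
$$\mathcal G=\{Dg\cap\Lambda_{2L}=g'\cap\Lambda_{2L}\}$$
fails with probability at most $C\eta L=C\delta^2$.

Take $u\in\D$ with $|u|\le1$ and $NQ_{m+i\eta}(u)\le4b$. As before write
$u_{g'}(z,\e)=u(g'-z,\e)$. Choose a cutoff $0\le\zeta\le1$ on the plane,
depending measurably on $g'$, with the following properties. It equals $1$ on
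$\Lambda_{(1-\delta)L}$, vanishes outside $\Lambda_L$, is constant near each
slit of $g'$, and has gradient at most $C/(\delta L)$. This is possible
because the slits are bounded in size and uniformly separated.

On $\mathcal G$ the map $D$ identifies the relevant parts of $\Sigma^g$ and
$\Sigma^{g'}$, respecting the gluings and the connection. Hence
$$\psi=\mathbf 1_{\mathcal G}\cdot(\zeta u_{g'})\circ D$$
is a Lipschitz test function on $\Sigma^g$, supported over $D^{-1}\Lambda_L$.
Let $\psi^g=\EE[\psi\mid g]$, and average over translations:
$$u'(g,\e)=\frac\lambda{|\Lambda_L|}\int_{\R^2}\psi^{g+z}(z,\e)\,dz .$$
The integrand is supported on a set of area $|\Lambda_L|/\lambda$. So
$u'\in\D$ and $|u'|\le1$. Stationarity and Jensen's inequality give
$$\langle f,u'\rangle=\frac\lambda{|\Lambda_L|}\,\EE\int_{\Sigma^g}f_g\bar\psi,
\qquad
Q_{m'+i\eta}(u')\le\frac\lambda{|\Lambda_L|}\,\EE\,Q_{m'+i\eta}(\psi),$$
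where the last energy is computed on $\Sigma^g$.

We estimate the pairing first. The function $f$ depends on boundedly many
centers near the origin, in a Lipschitz way. So on $\mathcal G$ we have
$|f_g\circ D^{-1}-f_{g'}|\le C_f\eta$ over $\Lambda_L$. This is at most $bq$
once $N\ge C_f$. The cutoff costs at most $2\delta\|f\|_1\le8\delta b$. By the
mean ergodic theorem, the average of $|f_{g'}|$ over $\Lambda_L$ has
$L^2(\PP)$ norm at most $5b$ for large $L$. So by Cauchy--Schwarz the failure
of $\mathcal G$ costs at most $Cb\delta$. Altogether
$$\Re\langle f,u'\rangle\ge\Re\langle f,u\rangle-Cb\delta .$$

For the energy, a change of variables and \eqref{e:Q} show that on
$\mathcal G$
$$Q_{m'+i\eta}(\psi)=Q_{m+i\eta/\lambda}(\zeta u_{g'})
\le(1+C\eta)\,Q_{m+i\eta}(\zeta u_{g'}).$$
The Leibniz rule gives
$$\frac1{|\Lambda_L|}\,\EE\,Q_{m+i\eta}(\zeta u_{g'})
\le(1+\delta)\,Q_{m+i\eta}(u)+\frac C{\delta^3\eta L^2}.$$
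Our choice of parameters makes $N/(\delta^3\eta L^2)=b\delta$. Hence
$$NQ_{m'+i\eta}(u')\le NQ_{m+i\eta}(u)+Cb\delta .$$
Taking the supremum over $u$ proves \eqref{e:slope}.

\smallskip\noindent\emph{Step 3: iteration.}
Let $z$ be uniformly distributed on the circle $|z|=\frac12$, and put
$$\tau=m+i\eta\,\frac{1+z}{1-z},\qquad P=\frac{1-|z|^2}{|1-z|^2}.$$
Then $\Im\tau=\eta P$ and $|\Re\tau-m|\le\frac43\Im\tau$. Also $\EE P=1$, so
$\gamma=\EE P^{1/8}<1$. Lemma \ref{l:super} and \eqref{e:slope} give
$$\rho(\eta)\ge\EE R(\tau)\ge\EE\rho(\eta P)-Cb(N\eta/b)^{1/8}
\qquad\text{for all }\eta>0 .$$
Iterating with independent copies $P_1,P_2,\dots$ of $P$, we get
$$\rho(\eta)\ge\EE\rho(\eta P_1\cdots P_n)-\frac{Cb}{1-\gamma}(N\eta/b)^{1/8}.$$
Since $\EE(P_1\cdots P_n)^{1/8}=\gamma^n$, the products tend to $0$ in
probability. So \eqref{e:low} yields
$$\rho(\eta)\ge b/3-Cb(N\eta/b)^{1/8}.$$
Choose $q_0>0$ with $Cq_0^{1/8}\le1/6$, and take $\eta=q_0b/N$. Comparing with
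\eqref{e:up} we obtain $b/6\le t^2/(2q_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:every}]
Let $h$ be an eigenfunction of modulus one, transferred to $\M$ as above. For
every $n$ the function $h^n$ is invariant under the $nk$-twisted flow. The
constant in Lemma \ref{l:key} does not depend on the twist, so
$$\mu\big(|(Y_th/h)^n-1|>\tfrac12\big)\le Ct^2\qquad\text{for all }n .$$
If $|\xi|=1$ and $\xi\ne1$, the Ces\`aro mean of $|\xi^n-1|^2$ is $2$. Hence
$|\xi^n-1|>\frac12$ for a set of $n$ of lower density at least $\frac13$.
Averaging over $n$ gives $\mu(Y_th\ne h)\le3Ct^2$. Cutting $t$ into $j$ equal
steps improves this to $3Ct^2/j$. Therefore $Y_th=h$ for all $t$.

Thus $h$ is invariant under the twisted flows in two independent directions.
On each sheet of $\Sigma^g$ it must have the form $c_\e e^{ik\e_2y}$, where
$c_\e$ depends on $g$. Rule (a) gives $c_{(\e_1,\e_2)}=c_{(-\e_1,\e_2)}$. Rule
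(b) gives
$$c_{(\e_1,\e_2)}=e^{ik(1-2\e_2y_j)}\,c_{(\e_1,-\e_2)}\qquad\text{for every }j .$$
Using both values of $\e_2$ and all $j$, we find that $e^{2iky}=1$ for every
$y\in\Gamma_y$.

The group $\Gamma_y$ is almost surely dense. Otherwise it would almost surely
equal a fixed group $\frac1n\Z$. With positive probability a large box
contains two centers with different ordinates. A vertical stretch by an
irrational factor close to $1$ makes their difference irrational, and this
contradicts (G2).

So $k=0$, and the four constants $c_\e$ coincide. By ergodicity of $\PP$ the
function $h$ is constant. Applied to invariant functions with values $\pm1$,
this shows that $\Phi^\theta_t$ is ergodic. Every eigenfunction then has
constant modulus, and so is constant.
\end{proof}

\subsection{What is not proved}
Theorems \ref{t:ae} and \ref{t:every} concern the flow seen from the particle.
We do not know whether the flow $\phi^\theta_t$ on the infinite table of a
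dilute gas is recurrent, let alone ergodic. For general stationary laws it
need not be ergodic \cite{FrUl}. Gibbs measures with a pure hard core, for
which $\omega$ is an indicator function, are covered by Theorem \ref{t:ae} but
not by Proposition \ref{p:gibbs}. We also do not know whether the exceptional
times in Corollary \ref{c:ehr} can be removed for a dilute gas.

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{p:gibbs}]
Condition (G1) is clear. For (G2) we use an integration by parts of the kind
introduced by Mermin \cite{Me}. We treat the horizontal stretch; the vertical
one is identical.

Let $\beta$ be a smooth function, equal to $1$ on $\Lambda_2$ and supported in
the interior of $\Lambda_3$. Consider the vector field
$\xi(z)=(x\beta(z/L),0)$. Its flow at time $t=\log\lambda$ carries $g$ to a
configuration which agrees with $Dg$ in $\Lambda_L$. The Lipschitz constants
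of $\xi$ and of $(\xi\cdot\nabla)\xi$, and the function
$\xi\cdot\nabla\dv\xi$, are bounded independently of $L$.

Condition on the centers outside $\Lambda=\Lambda_{3L}$. The centers inside
then have the law
$$\frac1{\mathcal Z}\sum_{n\ge0}\frac{\alpha^n}{n!}\,
p_n(z_1,\dots,z_n)\,dz_1\cdots dz_n ,$$
where $p_n$ is the product of $\omega(z_j-z_k)$ over all pairs with at least
one member inside. Let $\xi$ act diagonally on $\Lambda^n$. Its flow changes
this law in total variation by at most
\begin{equation}\label{e:tv}
\frac{|t|}{\mathcal Z}\sum_n\frac{\alpha^n}{n!}\int|\dv(p_n\xi)| .
\end{equation}

For the moment replace $\omega$ by $(\omega+s)/(1+s)$ with $0<s<1$, so that
$p_n>0$. Put $B=\dv(p_n\xi)/p_n$. Integration by parts gives
$\int B^2p_n=-\int(\xi B)\,p_n$. Call a pair \emph{close} if its distance is
within the range of the interaction. A nonnegative function with bounded
second derivatives satisfies $|\nabla\omega|^2\le C\omega$. Together with the
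bounds on $\xi$, this gives
$$|\xi B|\le Cn+C\sum_{\text{close pairs}}\omega(z_j-z_k)^{-1}.$$
Let $p_n^{jk}$ be $p_n$ with the factor of the pair $j,k$ omitted. By
Cauchy--Schwarz,
$$\Big(\int|\dv(p_n\xi)|\Big)^2\le C\int p_n\cdot
\int\Big(np_n+\sum_{\text{close pairs}}p_n^{jk}\Big).$$
This inequality persists as $s\to0$, so it holds for the original $\omega$.

In each term of the last integral choose an inside center $z_j$, belonging to
the omitted pair if there is one. Bound by $1$ all the factors which involve
$z_j$. Where the remaining product is nonzero, the other centers satisfy (G1),
so only boundedly many of them are close to $z_j$. The last integral is
therefore at most $Cn|\Lambda|\int p_{n-1}$. One more application of
Cauchy--Schwarz, to the sum over $n$, bounds \eqref{e:tv} by
$$C|t|(\alpha|\Lambda|)^{1/2}\le C'|\lambda-1|L .$$
The bound does not depend on the outside configuration, and (G2) follows.
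\end{proof}

\end{document}
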